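\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\MC}{M^{\mathbb C}}
\newcommand{\G}{\mathfrak G}
\newcommand{\e}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp regularity of CR-mappings]{Sharp regularity of CR-mappings between infinite type hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M\subset\C^N$ be a real-analytic hypersurface containing a connected complex hypersurface $X$, and let $k\geq1$. We prove that all germs along $X$ of $C^k$ CR-diffeomorphisms from $M$ to real-analytic hypersurfaces are analytic if and only if $k\geq\kappa$. Here $\kappa$ is the largest order to which a sectorial infinitesimal symmetry of $M$ vanishes on $X$. For Fuchsian type hypersurfaces in $\C^2$, and for a larger explicit class, $\kappa$ is finite. This replaces the $C^\infty$ hypothesis in a theorem of Ebenfelt, Kossovskiy and Lamel by the optimal one.
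\end{abstract}

\maketitle

\section{Introduction}

A basic question in Several Complex Variables asks how much smoothness forces a CR-diffeomorphism between real-analytic hypersurfaces to be analytic. For strictly pseudoconvex hypersurfaces one continuous derivative is enough, by the reflection principle of Lewy and Pinchuk. We refer to \cite{ber} for this result and for the general theory of CR-maps.

In $\C^2$, smooth CR-diffeomorphisms are analytic at all points of finite type \cite{bjt}. Through any other point of a Levi-nonflat hypersurface $M$ passes a complex curve $X\subset M$. At such points, analyticity was proved by Ebenfelt \cite{eb} for $1$-nonminimal hypersurfaces, by Ebenfelt and Huang \cite{eh} for maps extending to one side, and by Baouendi, Huang and Rothschild \cite{bhr} for algebraic hypersurfaces. Kossovskiy and Lamel \cite{kl1} showed that it fails in general, even for $C^\infty$ diffeomorphisms; see also \cite{kls}.

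Near a generic point of $X$ there are coordinates $(z,w)$, $w=u+iv$, in which $M$ reads
\begin{equation}\label{adm}
v=\frac12u^m\Bigl(\pm|z|^2+\sum_{j,l\geq2}h_{jl}(u)z^j\bar z^l\Bigr),\qquad m\geq1
\end{equation}
(see \cite{ks}). Ebenfelt, Kossovskiy and Lamel \cite{ekl} proved that every $C^\infty$ CR-diffeomorphism from $M$ to a real-analytic hypersurface is analytic when $M$ is of \emph{Fuchsian type}. Their condition is a list of lower bounds for $\ord h_{jl}$, with $j+l\leq 2m+4$. A result for infinitesimal automorphisms had been obtained earlier in \cite{kl2}.

This leaves open how many derivatives are really needed, what the exact class of hypersurfaces is, and what happens in higher dimension. We show that a single invariant answers all three questions.

Let $M\subset\C^N$, $N=n+1\geq 2$, be a real-analytic hypersurface, and let $X\subset M$ be a connected complex hypersurface. Near a point $p\in X$, choose coordinates $Z=(z,w)\in\C^n\times\C$ with
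\begin{equation}\label{graph}
p=0,\qquad X=\{w=0\},\qquad M=\{v=u\,\psi(z,\bar z,u)\}.
\end{equation}
Then $x=(x',u)$, with $x'=(\re z,\im z)$, are coordinates on $M$. Giving them complex values, we obtain the complexification $\MC$, on which $T^{1,0}M$ and $T^{0,1}M$ become holomorphic distributions. A \emph{symmetry} is a holomorphic vector field on an open subset of $\MC$ whose flow preserves both distributions. At a real point, the germs of symmetries form the complexified algebra of analytic infinitesimal CR-automorphisms.

\begin{definition}
Let $\kappa(M,p)\in[-\infty,+\infty]$ be the supremum of the numbers $r$ for which there is a nonzero symmetry $\Xi=O(|u|^r)$ on a set $B\times S$. Here $B\subset\C^{2n}$ is a ball about $0$, and $S\subset\C$ is an open sector with vertex $0$, of any direction, opening and radius. Put $\kappa(M,X)=\sup_{p\in X}\kappa(M,p)$.
\end{definition}

A change of coordinates multiplies $u$ by a unit, so these numbers are invariants. We shall see that $\kappa(M,p)=\kappa(M,X)$ on an open dense subset of $X$, which includes every point where $M$ has the form \eqref{adm}. Our main result is the following.

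\begin{theorem}\label{main}
Let $M\subset\C^N$ be a real-analytic hypersurface, $X\subset M$ a connected complex hypersurface, and $k\geq1$ an integer. The following are equivalent.
\begin{enumerate}
\item[(i)] Every germ, at any point of $X$, of a $C^k$ CR-diffeomorphism from $M$ to a real-analytic hypersurface $M^*\subset\C^N$ is analytic.
\item[(ii)] $k\geq\kappa(M,X)$.
\end{enumerate}
For $k=\infty$, property {\rm(i)} holds if and only if $\kappa(M,X)<+\infty$. When {\rm(i)} fails, it fails at every point of an open dense subset of $X$.
\end{theorem}

In particular, whenever $C^\infty$ smoothness implies analyticity along $X$, so does some finite smoothness. In the absence of symmetries, no Fuchsian condition is needed at all.

\begin{corollary}\label{nosym}
If $M$ has no nonzero germs of analytic infinitesimal CR-automorphisms at points of $M\setminus X$, then {\rm(i)} holds with $k=1$.
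\end{corollary}

We next make the result explicit in $\C^2$.

\begin{theorem}\label{fuchs}
Let $M\subset\C^2$ have the form \eqref{adm} at some point of $X$, with
\begin{equation}\label{five}
\ord h_{22}\geq m-1,\qquad \ord h_{23},\ \ord h_{24},\ \ord h_{33},\ \ord h_{34}\geq2m-2 .
\end{equation}
Then $\kappa(M,X)\leq1+\max\re\lambda$, where $\lambda$ runs over the eigenvalues of an $8\times8$ matrix. This matrix depends only on $m$, the sign in \eqref{adm}, and the five Taylor coefficients of the orders appearing in \eqref{five}. If the five inequalities are strict, then $\kappa(M,X)\leq1$, so that all $C^1$ CR-diffeomorphisms are analytic along $X$.
\end{theorem}

The inequalities \eqref{five} are five of those required in \cite{ekl}. They are also weaker than the condition of \cite{kl2}, which asks for $\ord h_{24},\ord h_{34}\geq3m-3$. For each $m$, every real number $\alpha\geq m$ is the value of $\kappa$ for some hypersurface satisfying \eqref{five} (Example \ref{ex}).

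Invertibility of the map can be relaxed as well.

\begin{theorem}\label{noninv}
Let $M,X$ be as in Theorem \ref{main}, and let $H$ be a $C^k$ CR-map from $M$ to a real-analytic hypersurface $M^*\subset\C^N$. Suppose that, for an integer $s\geq0$, the complex Jacobian of $H$ is not $o(|w|^s)$ at some point of $X$. If
$$\infty>k\geq\max\{2s+1,\ \kappa(M,X)+s\},$$
then $H$ is analytic near $X$.
\end{theorem}

\begin{remark}
The range $k\geq1$ cannot be enlarged. In normal coordinates, the map $(z,w)\mapsto(z,w^{1/3})$ is always a nonanalytic CR-homeomorphism of $M$ onto a real-analytic hypersurface. The latter is $v=uy$, where $y$ solves $3y-y^3=(1-3y^2)\psi(z,\bar z,u^3(1-3y^2))$.
\end{remark}

\begin{remark}
At an individual point outside the open dense set in Theorem \ref{main}, fewer than $\kappa(M,X)$ derivatives might suffice. We do not determine the threshold for germs at such a point.
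\end{remark}

The argument of \cite{ekl} shows that the Taylor series of the map converges and that the flat remainder vanishes. A $C^k$ map has no Taylor series, and we proceed differently. We rescale in the variable $u$ and prove that the rescaled maps lie in a finite-dimensional analytic family. This allows us to continue the map around $X$. Its monodromy, and the discrepancy between the two sides of $X$, turn out to be flows of symmetries which are $o(|u|^k)$. Such symmetries vanish when $k\geq\kappa$.

\section{Preliminaries}

\subsection{Infinite type real hypersurfaces}\label{ss:inf}
The standard facts used here can be found in \cite{ber}. In normal coordinates, $\MC$ is the set of pairs $(Z,\zeta)$, $\zeta=(\chi,\tau)$, with $\rho:=w-\Theta(z,\chi,\tau)=0$, where
$$\Theta(z,0,\tau)=\Theta(0,\chi,\tau)=\tau,\qquad\Theta(z,\chi,0)=0 .$$
On $\MC$, the functions $w$, $\tau$ and $u=(w+\tau)/2$ differ by factors close to $1$. The two distributions are tangent to the fibers of the projections to $Z$ and to $\zeta$. Hence a symmetry is locally a sum $\Xi=\xi(Z)+\tilde\xi(\zeta)$ of holomorphic vector fields with
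\begin{equation}\label{tang}
\rho_Z\cdot\xi+\rho_\zeta\cdot\tilde\xi=0\quad\text{on }\MC .
\end{equation}
An \emph{equivalence} is a local biholomorphism between complexifications which respects both distributions.

A connected $M$ is \emph{holomorphically degenerate} if at one point, and then at every point, \eqref{tang} has a solution $\xi\neq0$ with $\tilde\xi=0$. In this case $e^{-1/w}\xi$ is a symmetry which is flat in a sector, so $\kappa(M,p)=+\infty$ for all $p\in X$.

Suppose that $M$ is holomorphically nondegenerate, and let $\bar L_1,\dots,\bar L_n$ be a basis of $T^{0,1}M$. Then there are multiindices $\alpha_0,\dots,\alpha_n$, of lengths at most $\ell$, say, such that
$$\delta:=\det(\bar L^{\alpha_0}\rho_Z,\dots,\bar L^{\alpha_n}\rho_Z)\not\equiv0 .$$
Write $\delta$ as a power of $u$ times a function $\delta_0$ with $\delta_0|_X\not\equiv0$. We call $p$ \emph{generic} if $\delta_0(p)\neq0$ for some such determinant. Generic points are open and dense in $X$, and the origin is generic for \eqref{adm}.

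The same factorization shows that a proper real-analytic subset of $M$ is contained in $X$ near each point of an open dense subset of $X$. We will often move the base point into such a subset. This is permitted by the theorem of Hanges and Treves \cite{ht}: \emph{a continuous CR-function which extends holomorphically near one point of a connected complex submanifold of $M$ does so near all its points.}

For a $C^1$ CR-map $H$, we write $DH$ for the complex linear extension of $dH$. Its entries are continuous CR-functions.

\begin{lemma}\label{taylor}
A $C^k$ CR-function $f$ near $0\in M$ satisfies $f=\sum_{j\leq k}f_j(z)w^j+o(|u|^k)$, with holomorphic $f_j$.
\end{lemma}

\begin{proof}
Suppose that $f_0,\dots,f_{j-1}$ have been found, where $j\leq k$. Then $g=w^{-j}(f-\sum_{i<j}f_iw^i)$ is continuous on $M$ and CR off $X$. The CR vector fields have the form $\partial_{\bar z_i}+b_iu\partial_u$, and $g(z,\e u)\to g(z,0)$ uniformly as $\e\to0$. Passing to the weak limit in the rescaled equations, we see that $f_j=g(\cdot,0)$ is holomorphic.
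\end{proof}

\subsection{Reflection away from the complex locus}
The next lemma combines Webster's proof of the Lewy--Pinchuk theorem \cite{web} with Freeman's filtration \cite{fr}.

\begin{lemma}\label{reflect}
Let $M$ be holomorphically nondegenerate. Locally there is a proper real-analytic subset of $M$ off which every $C^1$ CR-diffeomorphism $H$ from $M$ to a real-analytic hypersurface $M^*$ is analytic.
\end{lemma}

\begin{proof}
Put $\mathcal V=T^{0,1}M$, and let $\mathcal K_i\subset T^{1,0}M$ be the annihilator of the covectors $\bar L^\alpha\rho_Z$, $|\alpha|\leq i$. Off a proper real-analytic subset, the $\mathcal K_i$ are bundles and $\mathcal K_\ell=0$. A section $V$ of $\mathcal K_i$ lies in $\mathcal K_{i+1}$ exactly when $[V,\mathcal V]\subset\mathcal K_i\oplus\mathcal V$. Let $G=H^{-1}$. We show by induction on $i\geq1$ that there is a local analytic submersion $\varphi$ with $\ker d\varphi=\re\mathcal K_i$ and with $\varphi\circ G$ analytic. The case $i=\ell$ is the lemma.

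For $i=1$, let $\varphi$ be a real submersion defining the Levi foliation. The map $\pi(Z,\zeta)=(Z,[\rho_Z])$ on $\MC$ has constant rank and kernel $\overline{\mathcal K}_1$. Hence $\varphi$ is a holomorphic function of $\pi$. Moreover $\pi\circ G=(G,[\rho_Z^*\,DG^{-1}])$. The Levi form of $M$ is nonzero, so neither $M$ nor $M^*$ contains a complex hypersurface through the points considered. By Tr\'epreau's theorem \cite{tr}, $G$ and $DG$ extend holomorphically to one side of $M^*$, continuously up to the boundary. Thus $\varphi\circ G$ extends to the part of $M^{*\C}$ where $Z$ lies on that side. This part contains a wedge with edge $M^*$. Since $\varphi\circ G$ is real on the edge, it is analytic by the edge-of-the-wedge theorem.

Given $\varphi$ for the index $i$, consider $\varphi_1(x)=(\varphi(x),d\varphi(\mathcal V_x))$, whose second component takes values in a Grassmannian. The map $\varphi_1\circ G=(\varphi\circ G,\,d(\varphi\circ G)(T^{0,1}M^*))$ is analytic. For a section $V$ of $\mathcal K_i$ we have $(V+\bar V)\bar L\varphi=d\varphi([V+\bar V,\bar L])$. Hence $\ker d\varphi_1=\re\mathcal K_{i+1}$, and $\varphi_1$ is a submersion onto its image.
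\end{proof}

\subsection{Linear differential equations with an isolated singularity}\label{ss:ode}
Consider a system $y'=A(w)y$, with $A$ meromorphic at $0$. We use the following classical alternative \cite{was}. If the singularity is \emph{regular}, there is a fundamental matrix $Y(w)w^C$, with $Y$ meromorphic and $C$ constant. If it is \emph{irregular}, there is a nonzero formal solution $e^{q(w)}w^a\hat y(w^{1/\nu})$. Here $\hat y$ is a formal power series and $q$ is a nonzero polynomial in $w^{-1/\nu}$ without constant term. Every direction on the Riemann surface of $\log w$ then lies in a sector in which some true solution has this asymptotic expansion.

\subsection{Subanalytic sets}\label{ss:sub}
\emph{Definable} will mean definable in $\R_{\rm an}$, that is, globally subanalytic. A definable set has finitely many components, each connected by piecewise $C^1$ paths. The finite members of a definable family have bounded cardinality (see \cite{dm} for these facts). By \cite[Corollary 2.15]{dmm}, a definable function is given piecewise by finitely many \emph{terms}. Terms are built from constants and variables by arithmetic operations, roots, and restricted analytic functions. The latter are analytic near a closed cube and are set equal to zero outside it.

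\section{The associated ODE for symmetries}

In this section $0$ is a generic point, and we work in a small neighborhood of it. Apply the operators $\bar L^{\alpha_i}$ to \eqref{tang} and use Cramer's rule. This gives the usual reflection identity
\begin{equation}\label{refl}
\xi(Z)=\delta^{-1}\sum_{|\alpha|\leq\ell}R_\alpha(Z,\zeta)\,\partial^\alpha\tilde\xi(\zeta)\quad\text{on }\MC,
\end{equation}
with holomorphic $R_\alpha$. There is a conjugate identity, in which $\xi$ and $\tilde\xi$ are exchanged. The coefficients of both have poles only on $\{u=0\}$.

\begin{lemma}\label{formal}
A formal symmetry at a point $(Z_0,\zeta_0)\in\MC\setminus\{u=0\}$ converges, and it is determined by the $2\ell$-jet of $\xi$ at $Z_0$.
\end{lemma}

\begin{proof}
Differentiating the conjugate identity expresses the $\ell$-jet of $\tilde\xi$ at $\zeta=(\chi,\bar\Theta(\chi,Z_0))$ through the $2\ell$-jet of $\xi$ at $Z_0$. Insert this in \eqref{refl}. We find that the composition of $\xi$ with
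$$(z,\chi)\mapsto\bigl(z,\Theta(z,\chi,\bar\Theta(\chi,Z_0))\bigr)$$
is convergent and determined by that jet. This map has generic rank $N$, since otherwise it would not depend on $\chi$ and $\delta(Z_0,\zeta_0)$ would vanish. Composition with a holomorphic map of full generic rank is injective on formal series, and only convergent series have convergent compositions \cite{eak}. This proves the claims for $\xi$, and the conjugate identity gives them for $\tilde\xi$.
\end{proof}

For $N=2$, a reduction of the following kind appears in \cite{kl2}.

\begin{proposition}\label{ode}
There are a system $y'=A(w)y$ of some size $d\geq0$ and matrices $R(z,w)$, $\tilde R(\chi,\tau)$, meromorphic with poles only at $w=0$, respectively $\tau=0$, with the following property. At each point of $\MC\setminus\{u=0\}$, the formulas
\begin{equation}\label{rep}
\xi=R(z,w)y(w),\qquad\tilde\xi=\tilde R(\chi,\tau)y(\tau)
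\end{equation}
give an isomorphism from the solutions of the system to the germs of symmetries. The components of $y$ are among the derivatives $\partial^\alpha\xi_i(0,w)$.
\end{proposition}

\begin{proof}
Differentiate \eqref{tang} to all orders along $\MC$ and evaluate at $\gamma(w)=((0,w),(0,w))$. We get countably many linear relations among the symbols $\partial^\alpha\xi_i$, $\partial^\alpha\tilde\xi_i$, with coefficients holomorphic in a fixed disc. Consider the vector space with these generators and relations over the field of meromorphic functions in the disc. Choose a maximal independent set $y$ among the $\partial^\alpha\xi_i$ with $|\alpha|\leq2\ell$, and complete it to a basis consisting of symbols.

For $w_0$ outside a countable set, all coefficients of all symbols in this basis are finite at $w_0$. Any values of the basis symbols then define a formal symmetry at $\gamma(w_0)$. By Lemma \ref{formal}, $y$ is already a basis, and the germs of symmetries at $\gamma(w_0)$ form a space of dimension $d$, the length of $y$.

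For a germ of a symmetry at any point of $\gamma$, all derivatives along $\gamma$ are therefore fixed meromorphic combinations of $y$. In particular $y'=Ay$. Now \eqref{refl} with $\chi=0$, and its conjugate with $z=0$, give \eqref{rep}. Shrink the disc so that $0$ is the only pole of $A,R,\tilde R$. By the dimension count, every solution gives a symmetry at $\gamma(w_0)$, and then everywhere by analytic continuation.

Finally, take a germ of a symmetry at an arbitrary point. By \eqref{refl} it continues along a path on which $\zeta$ is fixed and $z$ moves to $0$. It then continues along a path on which $Z$ is fixed and $\chi$ moves to $0$. This path ends on $\gamma$, so the germ has the form \eqref{rep}.
\end{proof}

Let $\G$ be the $d$-dimensional space of multivalued symmetries \eqref{rep}. We call $M$ \emph{regular} or \emph{irregular} at $0$ according to the type of the singularity of $y'=Ay$.

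In the regular case, $\G$ has a basis formed by the columns of
\begin{equation}\label{basis}
\Lambda(x)\,u^C,
\end{equation}
where $\Lambda$ is meromorphic with poles only on $\{u=0\}$. This form persists in all coordinates \eqref{graph}. A nonzero $\Xi\in\G$ thus has a convergent expansion $\sum u^\mu(\log u)^jV_{\mu j}(x')$. Let $\ord\Xi$ be the least $\re\mu$ that occurs. It takes at most $d$ values on $\G$. We have $\Xi=O(|u|^r)$ in every sector when $r<\ord\Xi$. Conversely,
\begin{equation}\label{littleo}
\Xi=o(|u|^r)\text{ along a ray, for all $x'$ in a real ball}\quad\Longrightarrow\quad\ord\Xi>r .
\end{equation}
Indeed, a nonzero finite combination of functions $t^je^{i\lambda t}$ with $\lambda$ real does not tend to $0$ as $t\to\infty$. Hence $\kappa(M,0)=\max\ord\Xi<+\infty$, the value being $-\infty$ if $d=0$.

In the irregular case, Section \ref{ss:ode} provides, in a sector about any direction, a symmetry with
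\begin{equation}\label{irr}
\xi=e^{q(w)}w^b\bigl(V(z)+o(1)\bigr),\qquad V\not\equiv0 .
\end{equation}
The expansion of $\xi$ is nonzero because $y$ consists of derivatives of $\xi$. In a direction where the leading term of $q$ has negative real part, both $\xi$ and $\tilde\xi$ are flat. Hence $\kappa(M,0)=+\infty$.

\begin{corollary}\label{const}
At every generic point $p$ we have $\kappa(M,p)=\kappa(M,X)$.
\end{corollary}

\begin{proof}
The discussion above does not use the reality of the base point: at a complex point, one obtains normal coordinates by changing $Z$ and $\zeta$ separately. So it applies at all points of $\{u=0\}\subset\MC$ where $\delta_0$ and its conjugate are nonzero, and it shows that $\kappa$ is locally constant there. Near any $p_0\in X$ these points form a connected set. Thus $\kappa$ takes a single value at the generic points near $p_0$. By restriction of symmetries, $\kappa(M,p_0)$ is at most this value. Since $X$ is connected, the claim follows.
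\end{proof}

We also need a stabilization property, familiar from the theory of rigid geometric structures \cite{gr}. Symmetries are the solutions of a first order linear system on $\MC$, which we call the \emph{symmetry equations}. Put $\ell_1=2\ell+1$, and write $J^i$ for $i$-jets.

\begin{lemma}\label{stab}
There are $K>\ell_1$ and a proper analytic subset $\Sigma\subset\MC$ with the following property. If a vector field satisfies the symmetry equations to order $K$ at a point $x\notin\Sigma$, then its $(\ell_1+1)$-jet at $x$ is the jet of an element of $\G$.
\end{lemma}

\begin{proof}
For each $K$, the $(\ell_1+1)$-jets in question form a projection of the kernel of a holomorphic matrix. Its dimension is a constant $d_K$ off a proper analytic set $\Sigma_K\supset\{u=0\}$. The sequence $d_K$ is nonincreasing, hence eventually constant. At a point outside all the $\Sigma_K$, the stable space consists of jets of formal solutions, because an inverse system of finite-dimensional spaces satisfies the Mittag-Leffler condition. By Lemma \ref{formal} the stable value is $d$. The jets of elements of $\G$ span a subspace of dimension $d$ at every point with $u\neq0$, and the lemma follows.
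\end{proof}

\section{Rescaled hypersurfaces and their mappings}

\subsection{Tame sequences}
We start with a Noetherianity argument of the kind used in \cite{dd}.

\begin{lemma}\label{noether}
Let $F(x,a)$ be holomorphic near $\Omega\times\{0\}$, where $\Omega$ is a connected complex manifold. Let $a_j\to0$ with $F(\cdot,a_j)\not\equiv0$, and let $x_0\in\Omega$. Along a subsequence we have, near $x_0$,
$$F(x,a_j)=c_jG(x,b_j),\qquad c_j>0,\quad b_j\to0,$$
with $G$ holomorphic and $G(\cdot,0)\not\equiv0$. Along a further subsequence, $F(\cdot,a_j)/c_j$ converges locally uniformly on $\Omega$.
\end{lemma}

\begin{proof}
Write $F=\sum F_\alpha(a)(x-x_0)^\alpha$. The ideal generated by the $F_\alpha$ is generated by those with $\alpha$ in a finite set $I$. By Krull's theorem, $F=\sum_{\alpha\in I}F_\alpha(a)G_\alpha(x,a)$ with convergent $G_\alpha$. Put $c_j=\max_{\alpha\in I}|F_\alpha(a_j)|$. Along a subsequence the ratios $F_\alpha(a_j)/c_j$ converge, and we use their deviations from the limits as new parameters. The limit function has a Taylor coefficient of modulus $1$, so it is nonzero.

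The neighborhood of $x_0$ used here depends only on $F$. Cover $\Omega$ by countably many such neighborhoods and take a diagonal subsequence. The normalizing constants of two overlapping neighborhoods have a ratio with a finite nonzero limit. This gives the last claim.
\end{proof}

Arguing by contradiction, we obtain the following consequence. If $U\Subset\Omega$ is a ball in the real coordinate space and $L\subset\Omega$ is compact, then
\begin{equation}\label{remez}
\sup_L|F(\cdot,a)|\leq C\sup_U|F(\cdot,a)|\qquad\text{for all small }a .
\end{equation}

\begin{definition}
A sequence of functions $f_j$ on a real ball $U$ is \emph{tame} if $f_j=c_jF(\cdot,a_j)$, where the $c_j$ are constants, the real parameters $a_j$ tend to $0$, and $F$ is analytic near $\overline U\times\{0\}$. Sequences of maps or tensors are tame if their components are. A \emph{refinement} consists in passing to a subsequence and to a smaller ball, not necessarily concentric.
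\end{definition}

By Lemma \ref{noether}, after a refinement a tame sequence is either zero or has a representation in which $F$ has no zeros. If such a sequence is bounded, so are the $c_j$, and along a subsequence they can be absorbed in the parameters.

\begin{lemma}\label{tame}
The following statements hold after a refinement.
\begin{enumerate}
\item[(a)] Sums, products, quotients, roots and derivatives of tame sequences are tame. So are primitives of closed tame $1$-forms.
\item[(b)] Let $\{Y_{b,x}\}$ be a definable family of subsets of $\R$. Suppose that $f_j$ is continuous on $U$ and that, for some $b_j$ and all $x\in U$, the set $Y_{b_j,x}$ is finite and contains $f_j(x)$. Then $f_j$ is tame.
\item[(c)] Let $\eta_1,\dots,\eta_b$ be tame sequences of real vector fields which commute and are generically independent. Then there is a tame sequence of local diffeomorphisms $T$ such that $\eta_iT$ is the $i$-th standard basis vector, for $i\leq b$.
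\end{enumerate}
\end{lemma}

\begin{proof}
(a) For a sum, factor out the larger constant and treat the ratio of the two constants as a parameter. The other claims are clear from a representation without zeros.

(b) By Section \ref{ss:sub} there are finitely many terms $t_i$ such that each value $f_j(x)$ is one of the $t_i(b_j,x)$. We claim that each sequence $t_i(b_j,\cdot)$ is tame, by induction on the term. In view of (a), we need only consider a restricted analytic function of tame arguments $g_1,\dots,g_r$. After a refinement each $g_i\pm1$ has constant sign. Then either the arguments stay outside the unit cube and the result is $0$, or they stay inside. In the latter case they are bounded, their constants can be absorbed, and the composition is tame. After one more refinement, any two of the $t_i(b_j,\cdot)$ agree everywhere or nowhere. By continuity $f_j$ equals one of them.

(c) Represent the nonzero $b\times b$ minors of $(\eta_1,\dots,\eta_b)$ without zeros, and select the one with the largest constant. After renumbering, the span of the $\eta_i$ has a basis $\partial_i+\sum_{l>b}g_{il}(x,a_j)\partial_l$, $i\leq b$, with $g_{il}$ analytic near $a=0$. The flows of these fields give a change of coordinates which is analytic in $a$. In the new coordinates, the leaves of the span are the level sets of the last coordinates $x''$. The coframe dual to the $\eta_i$ along the leaves is tame and closed along the leaves. Let $t_1,\dots,t_b$ be its tame primitives, and put $T=(t,x'')$.
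\end{proof}

\subsection{Invariance of regularity}

\begin{proposition}\label{inv}
Let $H:(M,0)\to(M^*,0)$ be a $C^1$ CR-diffeomorphism which is analytic off $X$, and let both base points be generic. If $M$ is regular, then so is $M^*$.
\end{proposition}

\begin{proof}
Use normal coordinates in which $H$ preserves the sign of $u$. Suppose that $M^*$ is irregular, and take $\xi^*$ as in \eqref{irr} in a sector about the positive axis. On $M\cap\{u>0\}$, the field $DH^{-1}\cdot(\xi^*\circ H)$ comes from an element of $\G$. Fix a small real $x'$ with $V(H(x',0))\neq0$. Since $H$ is a $C^1$ diffeomorphism, some component $\varphi(u)$ of this field on the line through $(x',0)$ has no zeros for small $u>0$, and
$$\log\varphi(u)=(c+o(1))u^{-\beta},\qquad c\neq0,\quad\beta>0,$$
for a continuous branch of the logarithm.

On the other hand, let $\e_j\to0^+$. By \eqref{basis} and Lemma \ref{tame}(a), the sequence $\varphi(\e_ju)$ is tame after a refinement. So on some interval $[u_1,u_2]$, suitable constant multiples of it converge to a function without zeros. Then $\log\varphi(\e_ju_1)-\log\varphi(\e_ju_2)$ is bounded, a contradiction.
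\end{proof}

\subsection{Mappings close to the identity}
For the rest of this section, $M$ and $M^*$ are given as in \eqref{graph} and are regular at the generic point $0$. We also assume that the set $\Sigma$ of Lemma \ref{stab} lies in $\{u=0\}$.

Put $\sigma_\e(x',u)=(x',\e u)$, and let $M_\e$ be the pullback of $M$ under $\sigma_\e$. It is given by $v=u\psi(z,\bar z,\e u)$. The two distributions of $\MC_\e$ make sense for complex $\e$, and they are holomorphic in $\e$ near $0$. For a map $H$ we write $H_\e=\sigma_\e^{-1}\circ H\circ\sigma_\e$.

Pull back \eqref{basis} by $\sigma_\e$ and multiply on the right by $\e^{-C}$. The result is a basis of the symmetries of $M_\e$ which is meromorphic in $\e$. Clear the pole. As long as some constant combination of the basis vanishes at $\e=0$, divide it by $\e$ and use it in place of one of the basis fields. This stops, since each step lowers the order in $\e$ of a fixed nonzero minor of Taylor coefficients. We obtain fields
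$$\Xi^\e=(\Xi_1^\e,\dots,\Xi_d^\e),$$
holomorphic in $(x',\log u,\e)$ for small $x'$ and $\e u$. They form a basis of the symmetries of $M_\e$ for $\e\neq0$, and they remain linearly independent at $\e=0$. The same applies to $M^*$. In particular, any sequence of symmetries of $M_{\e_j}$ or $M^*_{\e_j}$, $\e_j\to0$, is tame after a refinement.

The next proposition is the key step.

\begin{proposition}\label{key}
Let $U\Subset\{u>0\}$ be a real ball on which $x'$ is small, and let $\e_j\to0^+$. Let $H_j$ be analytic CR-diffeomorphisms from $U\subset M_{\e_j}$ into $M^*_{\e_j}$ which tend uniformly to the identity. Then, after a refinement, $H_j=F(\cdot,a_j)$, where $F$ is analytic, $a_j\to0$ and $F(\cdot,0)=\id$.
\end{proposition}

\begin{proof}
Since the sequence is bounded, it suffices to show that it is tame. We drop the index $j$ and refine without further mention.

Let $\eta_1,\dots,\eta_d$ be a basis of the Lie algebra of real symmetries of $M_\e$ on $U$. Choose it so that $\eta_1,\dots,\eta_{d_0}$ span the center, and $\eta_1,\dots,\eta_b$ is a maximal generically independent subset of these. For a symmetry $\eta$ put $\eta^*=H_*\eta$. This is a symmetry of $M^*_\e$, so it extends to $U$. All the $\eta_i$ and $\eta_i^*$ are tame. Lemma \ref{tame}(c) gives maps $T$ and $T^*$ on $U$ for $\eta_1,\dots,\eta_b$ and $\eta_1^*,\dots,\eta_b^*$ respectively. Below, $x$ runs over a smaller ball, which $H$ maps into $U$.

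Let $\mathcal Z_x$ be the set of $(K+2)$-jets at $x$ of local diffeomorphisms $F$ with the following properties: $F(x)\in U$, and to order $K+1$ at $x$, $F$ pulls back the CR-structure of $M_\e^*$ to that of $M_\e$ and each $\eta_i^*$ to $\eta_i$. It contains the jet of $H$. For $F\in\mathcal Z_x$, let $I(x,F)$ be the component of $J^{\ell_1}(T^*\circ F)(x)$ orthogonal to the vectors
$$J^{\ell_1}(\eta_iT)(x),\qquad i\leq d_0 .$$
The sets $\mathcal Z_x$ and the map $I$ belong to definable families that do not depend on $j$. The parameters are $\e$ and the finitely many numbers entering the tame data.

We claim that $I(x,\cdot)$ is constant along every $C^1$ path $F_s$ in $\mathcal Z_x$. Represent the jets by polynomials, fix $s$, and write $\partial_sF_s=dF_s(Y)$. Differentiating the conditions that define $\mathcal Z_x$, we see that $Y$ satisfies the symmetry equations and $[Y,\eta_i]=0$ to order $K$ at $x$. By Lemma \ref{stab}, $Y$ has the same $(\ell_1+1)$-jet as a real symmetry $\eta$. The symmetries $[\eta,\eta_i]$ have zero $\ell_1$-jet, so they vanish by Lemma \ref{formal}. Thus $\eta$ is central, and $\eta^*=\sum_{i\leq b}a_i^*\eta_i^*$ for some functions $a_i^*$. Pulling back by $F_s$ gives $\eta=\sum(a_i^*\circ F_s)\eta_i$ to order $\ell_1$ at $x$. To the same order,
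$$\partial_s(T^*\circ F_s)=\eta(T^*\circ F_s)=(\eta^*T^*)\circ F_s=(a^*\circ F_s,0)=\eta T .$$
This proves the claim.

It follows that $I(x,\mathcal Z_x)$ is finite. By Lemma \ref{tame}(b), the function $\phi(x)=I(x,J^{K+2}H(x))$ is tame. Put $G=T^*\circ H$. By the definition of $I$, there are analytic functions $\gamma_i$ with
$$\partial^\alpha G=\phi_\alpha+\sum_{i\leq d_0}\gamma_i\,\partial^\alpha(\eta_iT),\qquad|\alpha|\leq\ell_1 .$$
Differentiate in $x_l$, and compare with the equation for the multiindex $\alpha+1_l$. We get
$$\sum_{i\leq d_0}(\partial_l\gamma_i)\,\partial^\alpha(\eta_iT)=\phi_{\alpha+1_l}-\partial_l\phi_\alpha,\qquad|\alpha|\leq2\ell .$$
The $2\ell$-jets of the $\eta_iT$ are independent, by Lemma \ref{formal} and the invertibility of $dT$. By Cramer's rule the $d\gamma_i$ are tame. Hence the $\gamma_i$ and $G$ are tame.

Finally, $H(x)$ lies in $\{y\in U:T^*(y)=G(x)\}$. This set is discrete and definable, hence finite. Lemma \ref{tame}(b) shows that $H$ is tame.
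\end{proof}

\begin{lemma}\label{log}
Let $F(x,a)$ be a holomorphic map near $(x_0,0)$, where $x_0\notin\{u=0\}$, with $F(\cdot,0)=\id$. There is a holomorphic $\C^d$-valued function $c(\e,a)$, with $c(0,0)=0$, such that
\begin{equation}\label{explog}
F(\cdot,a)=\exp\bigl(c(\e,a)\cdot\Xi^\e\bigr)
\end{equation}
whenever $(\e,a)$ is small, $\e\neq0$, and $F(\cdot,a)$ is a self-equivalence of $\MC_\e$. Moreover, $c\mapsto\exp(c\cdot\Xi^\e)$ is injective on a ball about $0$ independent of small $\e$.
\end{lemma}

\begin{proof}
Let $\pi$ be a list of $d$ Taylor coefficients at $x_0$ such that the vectors $\pi(\Xi_i^0)$ are independent. By the implicit function theorem, the equation $\pi(F(\cdot,a))=\pi(\exp(c\cdot\Xi^\e))$ has a unique small solution $c(\e,a)$. The same theorem gives the injectivity.

Both \eqref{explog} and the property of being a self-equivalence are analytic conditions on $(\e,a)$. By curve selection, it suffices to prove \eqref{explog} along a holomorphic curve $(\e(t),a(t))$ through $0$, with $\e(t)\not\equiv0$, on which $F_t=F(\cdot,a(t))$ is a self-equivalence.

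Since $F_t=\id+O(t)$, the logarithm of the operator $F_t^*$ converges $t$-adically. It is the Lie derivative along a vector field $\hat\Xi$, which is a formal series in $t$ without constant term. As $F_t^*$ preserves the two distributions, so does its logarithm. Thus $\hat\Xi$ solves the symmetry equations of $M_{\e(t)}$.

Let $\mathbb F$ be the field of meromorphic germs at $x_0$. For the family $M_{\e(t)}$, Lemma \ref{stab} is a statement about the generic ranks of matrices holomorphic in $(x,t)$. So it remains true over the field $\mathbb F((t))$, and
$$J^{\ell_1}\hat\Xi=\sum\hat c_i\,J^{\ell_1}\Xi_i^{\e(t)},\qquad\hat c_i\in\mathbb F((t)).$$
Differentiating in $x$ gives $\sum(\partial_l\hat c_i)J^{2\ell}\Xi_i^{\e(t)}=0$. Hence $\hat c_i\in\C((t))$. Since the $\Xi_i^0$ are independent, in fact $\hat c_i\in t\C[[t]]$. Thus $F_t=\exp(\hat c\cdot\Xi^{\e(t)})$ as formal series in $t$. Uniqueness in the formal implicit function theorem gives $\hat c=c(\e(t),a(t))$.
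\end{proof}

The invariant $\kappa$ enters through the following uniqueness statement.

\begin{lemma}\label{unique}
Let $r\geq\kappa(M,0)$. Let $\Phi=\id+o(|u|^r)$ be a self-equivalence of $\MC$ on $B\times S$, where $S$ is a sector about the positive axis. Suppose that, near $x_0=(0,1)$, we have $\Phi_\e=F(\cdot,a(\e))$ for all small $\e>0$, with $F$ as in Lemma \ref{log} and $a(\e)\to0$. Then $\Phi=\id$.
\end{lemma}

\begin{proof}
By Lemma \ref{log}, $\Phi_\e=\exp\eta_\e$, where $\eta_\e=c\cdot\Xi^\e$ and $c\to0$. If $\e'/\e$ is close to $1$, then $(\sigma_{\e'/\e})_*\eta_{\e'}$ is another small symmetry of $M_\e$ with the same exponential. So it equals $\eta_\e$. Hence $\Xi=(\sigma_\e)_*\eta_\e\in\G$ does not depend on $\e$.

Let $\varphi$ be a coordinate function, $g=\eta_\e\varphi$, and $U$ a small real ball about $x_0$. Then
$$\varphi\circ\Phi_\e-\varphi=\int_0^1g\circ\exp(s\eta_\e)\,ds .$$
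By \eqref{remez} and the Cauchy estimates, the integral differs from $g$ on $U$ by $o(1)\sup_U|g|$. So $\sup_U|g|\leq2\sup_U|\varphi\circ\Phi_\e-\varphi|$ for small $\e$. Undoing the scaling in each coordinate, we get $\Xi=o(u^r)$ for $u>0$ and small real $x'$. By \eqref{littleo} and the choice of $r$, we have $\Xi=0$.
\end{proof}

\section{Regularity of finitely smooth mappings}

By Lemma \ref{taylor}, the next proposition contains the sufficiency part of Theorem \ref{main}, including the case $k=\infty$. It also gives Corollary \ref{nosym}, since there $M$ is holomorphically nondegenerate and $d=0$.

\begin{proposition}\label{suff}
Let $r$ be a real number with $r\geq\max\{1,\kappa(M,X)\}$. Let $H$ be a germ at $p\in X$ of a $C^1$ CR-diffeomorphism to a real-analytic hypersurface $M^*$. If $H=P+o(|u|^r)$ for a holomorphic map $P$, then $H$ is analytic.
\end{proposition}

\begin{proof}
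Since $r\geq1$, we have $DP=DH$ on $X$, so $P$ is invertible. Replacing $H$ by $P^{-1}\circ H$, we may assume that $M$ and $M^*$ have the form \eqref{graph} and that $H(x)=x+o(|u|^r)$.

By the Hanges--Treves theorem, it suffices to prove analyticity at some point of $X$ near $p$. As $\kappa(M,X)<+\infty$, $M$ is holomorphically nondegenerate. By Lemma \ref{reflect}, so is $M^*$. Moving the base point, we arrange that it is generic for both hypersurfaces, that $H$ is analytic off $X$, and that $\Sigma\subset\{u=0\}$. By Proposition \ref{inv}, both hypersurfaces are regular. Note that $H_\e\to\id$ locally uniformly as $\e\to0^+$.

\smallskip
\emph{Step 1: a holomorphic family of equivalences.} Proposition \ref{key} gives $H_{\e_j}=F(\cdot,a_j)$ near a real point $x_0$, for some sequence $\e_j\to0^+$. The complex pairs $(\e,a)$ for which $F(\cdot,a)$ is an equivalence $\MC_\e\to M_\e^{*\C}$ form an analytic set containing the points $(\e_j,a_j)$. So this set contains a holomorphic curve $(t^\nu,a(t))$ through $0$. Put $E_t=F(\cdot,a(t))$, and from now on let $\e=t^\nu$. After translating $x'$ and rescaling, we may assume that $x_0=(0,1)$. Thus $E_t$ is an equivalence $\MC_\e\to M_\e^{*\C}$ on a neighborhood $B\times D$ of $(0,1)$, and $E_0=\id$.

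\smallskip
\emph{Step 2: continuation around $X$.} For real $\theta$, the map
$$E_t^\theta=\sigma_{e^{i\theta}}\circ E_{e^{i\theta/\nu}t}\circ\sigma_{e^{-i\theta}}$$
is an equivalence $\MC_\e\to M_\e^{*\C}$ on $B\times e^{i\theta}D$. Suppose that $E_t$ has been continued, holomorphically in $t$, along the unit circle up to $(0,e^{i\theta})$. Apply Lemma \ref{log} to $(E_t^\theta)^{-1}\circ E_t$. Near that point we get $E_t=E_t^\theta\circ\exp(c(t)\cdot\Xi^\e)$, with $c$ holomorphic and $c(0)=0$. The right side is holomorphic near $(B\times e^{i\theta}D)\times\{t=0\}$, so the continuation advances by a fixed angle.

After finitely many steps in both directions, the family
$$\mathcal E(\cdot;t,c)=E_t\circ\exp(c\cdot\Xi^\e)$$
is holomorphic for small $(t,c)$ near the closure of
$$\Omega=B'\times\{|\log|u||<\beta,\ |\arg u|<3\pi\}.$$
Here $B'$ is a smaller ball, $\beta>0$, and $u$ lies on the Riemann surface of the logarithm.

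\smallskip
\emph{Step 3: the family contains $H_\e$.} We claim that, for all small $\e>0$,
\begin{equation}\label{Hfam}
H_\e=\mathcal E(\cdot;\e^{1/\nu},c(\e))\quad\text{with }c(\e)\to0,
\end{equation}
at the real points of $\Omega$ with $\arg u=0$. It suffices to show that every sequence $\e_j\to0^+$ has a subsequence with this property. By Proposition \ref{key}, along a subsequence we have $H_{\e_j}=F(\cdot,a_j)$ near one of these real points, for a new family $F$. Lemma \ref{log}, applied to $E_t^{-1}\circ F(\cdot,a)$ with parameters $(t,a)$, gives \eqref{Hfam} near that point. By analyticity it holds at all of them.

The extensions given by \eqref{Hfam} for different $\e$ agree where they overlap, since they agree at real points. So $H|_{u>0}$ extends to an equivalence $H^+$ on $B'\times\{0<|u|<\e_0,\ |\arg u|<3\pi\}$. Applying \eqref{remez} to each component of $\mathcal E-\id$, we find that $H^+=\id+o(|u|^r)$ on this whole set.

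\smallskip
\emph{Step 4: the monodromy.} In a sector about the positive axis, put
$$\Phi(x',u)=(H^+)^{-1}\bigl(H^+(x',e^{2\pi i}u)\bigr).$$
The inverse exists since $dH^+\to\id$, by the Cauchy estimates. By Step 3, $\Phi$ satisfies the hypotheses of Lemma \ref{unique}. Hence $H^+$ is single-valued. Being bounded, it extends holomorphically across $\{u=0\}$.

\smallskip
\emph{Step 5: the two sides.} Repeat Steps 1--4 for $u<0$, inside the domain of $H^+$. Near some point of $X$, the restrictions of $H$ to the two sides then extend to holomorphic equivalences $H^\pm=\id+o(|u|^r)$. Put $\Phi=(H^-)^{-1}\circ H^+$. Then $\Phi=\id+O(u^2)$, so $\Phi_\e$ is holomorphic in $\e$, with $\Phi_0=\id$. Lemma \ref{unique} gives $H^+=H^-$, and $H$ is analytic near that point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noninv}]
Again it suffices to find one point of $X$ at which $H$ is analytic. By Lemma \ref{taylor}, there is a holomorphic $P$ such that $H-P$ has zero $k$-jet along $X$. Then $\det DP=\det DH+o(|u|^{k-1})$. After lowering $s$ and moving the base point, $\det DP$ is $w^s$ times a unit. If $s=0$, Proposition \ref{suff} applies directly, so let $s\geq1$.

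The matrix $A=w^sDP^{-1}$ is holomorphic. Write
$$P(Z+w^sY)=P(Z)+w^sDP\cdot Y+w^{2s}Q(Z,Y),\qquad Q=O(|Y|^2).$$
Since $k\geq2s+1$, the function $w^{-2s}(H-P)$ is CR, of class $C^1$, and $o(|u|^{k-2s})$. By the holomorphic implicit function theorem, the equation
$$Y+AQ(Z,Y)=Aw^{-2s}(H-P)$$
has a solution $Y$ on $M$ with the same three properties. Then $G=Z+w^sY$ is a $C^1$ CR-embedding with $P\circ G=H$ and $G=\id+o(|u|^{k-s})$.

It remains to show that $G(M)$ is real-analytic. Let $\varrho(x,t)$ be the pullback by $P$ of a real defining function of $M^*$, in the coordinates $x$ and $t=v-u\psi$. Then $\varrho(x,0)=O(u^{k+1})$, while $|d\varrho|\geq c|u|^s$ on $\{t=0\}$. After moving the base point, $\varrho_t(x,0)$ is therefore $u^\nu$ times a unit, with $\nu\leq s$. The function $u^{-2\nu}\varrho(x,u^\nu y)$ is analytic. At $u=y=0$ it vanishes and has nonzero $y$-derivative. So its zero set is an analytic graph $y=y(x)$.

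On $G(M)$ we have $\varrho=0$ and $t=o(|u|^{k-s})=o(|u|^\nu)$. Hence $G(M)$ is the real-analytic hypersurface $t=u^\nu y(x)$. Proposition \ref{suff} with $r=k-s$ shows that $G$ is analytic, and so is $H=P\circ G$.
\end{proof}

\section{Optimality of the threshold}

We now complete the proof of Theorem \ref{main}. Let $p=0$ be a generic point, or any point of $X$ if $M$ is holomorphically degenerate. By Corollary \ref{const} and Section \ref{ss:inf}, we have $\kappa(M,p)=\kappa(M,X)$. We use normal coordinates.

\begin{proposition}
If $1\leq k<\kappa(M,p)<+\infty$, then $(M,p)$ has a nonanalytic CR-automorphism of class $C^k$.
\end{proposition}

\begin{proof}
Take $\Xi\in\G$ with $\ord\Xi>k$. On $M\cap\{u>0\}$, its real or its imaginary part is a nonzero infinitesimal CR-automorphism. The derivatives of this field up to order $k$ tend to $0$ at $X$. Extend it by zero to $\{u\leq0\}$. Its flow consists of $C^k$ CR-diffeomorphisms which fix $\{u\leq0\}$ pointwise. They are not all the identity, so they are not all analytic at $p$.
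\end{proof}

In the remaining case we use the gluing construction which realizes Stokes cocycles in local dynamics; compare \cite{mr}.

\begin{proposition}
If $\kappa(M,p)=+\infty$, there is a nonanalytic $C^\infty$ CR-diffeomorphism from $(M,p)$ onto a real-analytic hypersurface.
\end{proposition}

\begin{proof}
By Sections \ref{ss:inf} and 3, there is a nonzero symmetry $\xi+\tilde\xi$ with $\xi$ and $\tilde\xi$ holomorphic and flat on $\Delta\times S$, where $\Delta$ is a polydisc. We may assume that the sector $S$ stays away from the real directions. Let $S'$ be its complex conjugate. Let $S^\pm$ be the sectors containing $\R^\pm$ with $S^+\cap S^-=S\cup S'$. We shrink all domains slightly when needed.

Put $\phi=\exp\xi$ over $S$ and $\phi=\exp\bar{\tilde\xi}$ over $S'$, where $\bar f(Z)=\overline{f(\bar Z)}$. Then $(\phi,\bar\phi)$ preserves $\MC$ over $S\cup S'$, and $\phi-\id$ is flat. After multiplying the symmetry by a constant, we may assume that $\phi\neq\id$.

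Choose a smooth function $\beta(\arg w)$ on $S\cup S'$, equal to $0$ near the edges lying in $S^-$ and to $1$ near those lying in $S^+$. Over $S\cup S'$ put
$$G_-=\id+\beta\cdot(\phi^{-1}-\id),\qquad G_+=G_-\circ\phi .$$
Extend $G_\pm$ by the identity to $\Delta\times S^\pm$. The images of the standard complex structure under $G_+$ and $G_-$ agree. They define an integrable structure off $X$, which coincides with the standard one to infinite order along $X$. So it extends smoothly across $X$, and the Newlander--Nirenberg theorem gives a smooth chart $\Psi$ which is holomorphic for it.

As $\bar\partial\Psi$ is flat along $X$, we have $\Psi=\Psi_0(z)+\Psi_1(z)w+O(|w|^2)$ with holomorphic $\Psi_0,\Psi_1$. Composing with a biholomorphism, we may assume that $\Psi=\id+O(|w|^2)$. The maps $F_\pm=\Psi\circ G_\pm$ are holomorphic on $\Delta\times S^\pm$, and $F_+=F_-\circ\phi$ over $S\cup S'$.

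The maps $(F_\pm,\bar F_\pm)$ send the parts of $\MC$ over $S^\pm$ to bounded holomorphic graphs $v=\varphi_\pm(x)$. These agree over $S\cup S'$, because $(\phi,\bar\phi)$ preserves $\MC$. By Riemann's theorem they extend to a single holomorphic graph $v=\varphi(x)$ near $0$. The function $\varphi$ is real for real $x$, and so it defines a real-analytic hypersurface $M^*$.

Near $M\setminus X$ we have $G_\pm=\id$. Hence $H=\Psi|_M$ is a $C^\infty$ CR-diffeomorphism onto $M^*$, equal to $F_\pm$ on the two sides of $X$. If $H$ were analytic, both $F_+$ and $F_-$ would equal its holomorphic extension. This would force $\phi=\id$.
\end{proof}

\section{Fuchsian type hypersurfaces}

\begin{proof}[Proof of Theorem \ref{fuchs}]
By Corollary \ref{const} it suffices to estimate $\kappa(M,0)$. Write \eqref{adm} as
$$v=h=az\chi+\sum_{j,l\geq2}a_{jl}(u)z^j\chi^l,\qquad a=\pm u^m/2 .$$
By \eqref{five} and the reality of $h$,
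\begin{equation}\label{orders}
a_{22}=O(u^{2m-1}),\qquad a_{23},a_{32},a_{24},a_{42},a_{33},a_{34},a_{43}=O(u^{3m-2}).
\end{equation}
Let $\xi=f\partial_z+g\partial_w$ and $\tilde\xi=\tilde f\partial_\chi+\tilde g\partial_\tau$. Expand $f=\sum f_j(w)z^j$, and similarly $g,\tilde f,\tilde g$. The tangency condition is
$$\tfrac1{2i}(g-\tilde g)=h_zf+h_\chi\tilde f+\tfrac12h_u(g+\tilde g),\qquad w=u+ih,\quad\tau=u-ih .$$
We compare the coefficients of $z^j\chi^l$. Each resulting equation has a mirror image, obtained by exchanging letters with and without tilde, $a_{jl}$ with $a_{lj}$, and $i$ with $-i$. The terms with $l=0,1$ give
\begin{equation}\label{low}
\begin{gathered}
\tilde g_0=g_0,\qquad g_1=2ia\tilde f_0,\qquad g_j=0\quad(j\geq2),\qquad f_1+\tilde f_1=g_0'-mg_0/u,\\
af_2=2ia^2\tilde f_0'-2a_{22}\tilde f_0,\qquad af_j=-2a_{j2}\tilde f_0\quad(j\geq3).
\end{gathered}
\end{equation}
The terms $z^2\chi^2$, $z^3\chi^2$ and $z^3\chi^3$ give
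\begin{equation}\label{e22}
ia^2(f_1-\tilde f_1)'=a_{22}g_0'-a_{22}'g_0-2a_{22}(f_1+\tilde f_1)-3a_{32}f_0-3a_{23}\tilde f_0,
\end{equation}
\begin{multline}\label{e32}
\tfrac i4a^2g_1''-\tfrac i2aa'g_1'-ia^2f_2'+\tfrac12a^3\tilde f_0''
=a_{22}\bigl(2f_2-3ia\tilde f_0'-\tfrac12g_1'\bigr)+\tfrac12a_{22}'g_1\\
+a_{32}(3f_1+2\tilde f_1-g_0')+a_{32}'g_0+4a_{42}f_0+3a_{33}\tilde f_0,
\end{multline}
\begin{equation}\label{e33}
\tfrac12a^3(f_1+\tilde f_1)''-\tfrac16a^3g_0'''+\tfrac12a^2a'g_0''=a_{33}'g_0-a_{33}g_0'+W+\tilde W .
\end{equation}
Here $\tilde W$ is the mirror image of
$$W=3iaa_{22}f_1'+4iaa_{32}f_0'+a_{23}\bigl(2f_2-\tfrac12g_1'\bigr)+\tfrac12a_{23}'g_1+3a_{33}f_1+4a_{43}f_0 .$$

Put $\vartheta=u\,d/du$, $G=g_0/u$, and
$$y=(G,\ \vartheta G,\ \vartheta^2G,\ f_1-\tilde f_1,\ f_0,\ \vartheta f_0,\ \tilde f_0,\ \vartheta\tilde f_0).$$
Substitute \eqref{low}. Divide \eqref{e22} by $ia^2/u$, and divide \eqref{e32} and \eqref{e33} by $a^3/u^2$. The three equations become
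\begin{gather*}
\vartheta(f_1-\tilde f_1)=\dots,\\
\bigl(2\vartheta^2+2(m-1)\vartheta+\tfrac12m(m+1)\bigr)\tilde f_0=\dots,\\
\tfrac13\vartheta(\vartheta^2+3m-1)G=\dots,
\end{gather*}
where the dots collect the terms containing some $a_{jl}$. Use the first equation to eliminate $\vartheta(f_1-\tilde f_1)$ from the third. By \eqref{orders}, the dots are then linear forms in $y$ with holomorphic coefficients. The values of these coefficients at $u=0$ involve only the Taylor coefficients of the orders shown in \eqref{orders}. Together with the mirror equation for $f_0$, we obtain a Fuchsian system $\vartheta y=A(u)y$ of size $8$.

By \eqref{low}, a nonzero symmetry has $y\neq0$. If the symmetry is $O(|u|^r)$ in a sector, then $y=O(|u|^{r-1})$ in a smaller one. This forces $r-1\leq\max\re\lambda$, where $\lambda$ runs over the eigenvalues of $A(0)$.

If the inequalities \eqref{five} are strict, the coefficients of the dots vanish at $u=0$. The eigenvalues are then $0$, $\pm\sqrt{1-3m}$ and $\frac12(1-m\pm\sqrt{1-3m})$. None has positive real part, so $\kappa(M,0)\leq1$.
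\end{proof}

\begin{example}\label{ex}
Let $\alpha>0$ and $\beta=(\alpha+m-1)/2$. Pull back the quadric $\im w^*=|z^*|^2$ by the map $(z^*,w^*)=(\sqrt{\alpha/2}\,zw^\beta,w^\alpha)$. The resulting equation
$$\sin\bigl(\alpha\arctan(v/u)\bigr)=\tfrac\alpha2\,u^{m-1}|z|^2(1+v^2/u^2)^{(m-1)/2}$$
defines $v/u$ as an odd analytic function of $u^{m-1}|z|^2$. We obtain a hypersurface \eqref{adm} satisfying \eqref{five}.

Its symmetries are the pullbacks of those of the quadric, which are graded by the weights $-2,\dots,2$. The grading field is diagonal in $(z,w)$, so fields of different weights share no monomials. The fields of weight at most $1$ have order at most $\max\{1,\alpha/2\}$. The field of weight $2$ is
$$z^*w^*\partial_{z^*}+w^{*2}\partial_{w^*}=\alpha^{-1}w^\alpha\bigl((\alpha-\beta)z\partial_z+w\partial_w\bigr).$$
Hence $\kappa=\alpha$ when $\alpha\geq m$. For these hypersurfaces, all $C^k$ CR-diffeomorphisms are analytic exactly when $k\geq\alpha$.

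For $m=3$ and $\alpha=2$, the map $(z,e^{-1/w^2})$ is a nonanalytic $C^\infty$ CR-map into $\{v=u\tan|z|^2\}$. This is a variant of an example of Ebenfelt (see \cite{eb}). It shows that maps with flat Jacobian cannot be admitted in Theorem \ref{noninv}.
\end{example}

\end{document}
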